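\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.25in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\id}{\mathrm{id}}

\title[Rigidity and critical regularity on Euclidean spaces]{Differential rigidity and critical regularity\\ on Euclidean spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $n\geqslant1$ we give an explicit finitely generated group $\Gamma\subset\Diff^\infty(\R^n)$ with the following property. For any homeomorphism $f$ of $\R^n$, every faithful $C^1$ action of $\langle\Gamma,f\rangle$ on $\R^n$ is conjugate to the given one, and for $\beta>1$ the conjugacy is of class $C^\beta$ whenever the action is. This extends the differential rigidity and critical regularity theorems of Mann and Wolff from the line to all Euclidean spaces. We also show that no group supported in a ball has critical regularity on $\R^n$, $n\geqslant 2$: every countable locally indicable group acts faithfully and smoothly on every open manifold of dimension at least two.
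\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
By theorems of Whittaker \cite{Whittaker} and Filipkiewicz \cite{Filipkiewicz}, the abstract group $\Diff^r(M)$ remembers both the manifold $M$ and the regularity $r$. One would like to know how much of this information is already held by a finitely generated subgroup.

Kim and Koberda \cite{KK} showed that, on the circle and the compact interval, finitely generated groups detect every regularity $\alpha\geqslant1$. Mann and Wolff \cite{MW} found a second approach, which also covers the real line. They combine two properties of a group of diffeomorphisms: \emph{differential rigidity}, meaning that it has only one faithful action up to differentiable conjugacy, and \emph{map recognition}, meaning that other homeomorphisms are determined by the relations that they satisfy with it. They posed the problem of finding differentially rigid groups in higher dimension. Recently Escayola and Nyberg-Brodda \cite{ENB} constructed groups of every critical regularity on $S^n$ and $\R P^n$, starting from the theorem of Brown, Rodriguez Hertz and Wang \cite{BRW} on actions of lattices of $\mathrm{SL}(n+1,\R)$ on compact $n$-manifolds.

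These higher dimensional results concern compact manifolds. On an open manifold, derivatives need not be bounded and orbits may escape to infinity; for instance, every finitely generated group acts smoothly and freely on some surface, by deck transformations. To our knowledge, the line has remained the only open manifold known to carry a finitely generated group with differential rigidity or with critical regularity.

\subsection{Results}
We solve the problem of Mann and Wolff for all Euclidean spaces (Theorem~\ref{thm:rigid}) and deduce that every critical regularity occurs there (Corollary~\ref{cor:crit}). We then study groups that fix an open set pointwise, on general open manifolds, and find that they behave quite differently (Theorems~\ref{thm:flex} and~\ref{thm:lip}).

Manifolds are smooth, connected and without boundary, unless stated otherwise. \emph{Open} means noncompact, and \emph{acyclic} means having the mod $2$ homology of a point. A map is of class $C^\beta$ if it is $C^{\lfloor\beta\rfloor}$ and its top derivatives are locally H\"older of exponent $\beta-\lfloor\beta\rfloor$. No condition is ever imposed at infinity.

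We use the terminology of \cite{MW}. A group $\Gamma\subset\Homeo(M)$ \emph{recognizes} a homeomorphism $f$ if every injective morphism $\langle\Gamma,f\rangle\to\Homeo(M)$ that is the identity on $\Gamma$ sends $f$ to $f$. A group $\Gamma\subset\Diff^\infty(M)$ is \emph{$C^\alpha$-rigid} if, for each $\beta\geqslant\alpha$, its faithful $C^\beta$ actions on $M$ are all $C^\beta$-conjugate to the given one. A subgroup of $\Diff^\alpha(M)$ has \emph{critical regularity $\alpha$} if it embeds in $\Diff^\beta(M)$ for no $\beta>\alpha$.

\subsection*{The groups}
View $\R$ as the universal cover of $\R P^1$ through $x\mapsto\tan\pi x$, and let $H\subset\Diff^\infty(\R)$ be the group of all lifts of elements of $\PSL(2,\Z[1/6])$. The product $H^n$ acts on $\R^n$ coordinatewise, and is normalized by the finite group $W$ of signed permutation matrices. Let $I=(-\frac12,\frac12)$, choose any nontrivial smooth diffeomorphism $e$ with compact support in $I^n$, and set
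\[
\Gamma_0=H^n\rtimes W,\qquad \Gamma=\langle\Gamma_0,e\rangle .
\]
The group $\Gamma_0$ is finitely presented and acts by real analytic maps.

\subsection*{First result: map recognition}

\begin{theorem}[Map recognition]\label{thm:reco}
Let $G\subset\Homeo(\R^n)$ be a group containing $\Gamma_0$ and a nontrivial homeomorphism with compact support in $I^n$. Then every injective morphism $G\to\Homeo(\R^n)$ that is the identity on $H^n$ is the conjugation by an integer translation.

In particular, $\Gamma_0$ recognizes all homeomorphisms with compact support in $I^n$, and $\Gamma$ recognizes all homeomorphisms of $\R^n$.
\end{theorem}

The criteria of \cite[Theorem 1.2]{MW}, small supports and the contraction property, both fail for $\Gamma_0$. We use point reflections instead.

\subsection*{Main result: differential rigidity}

\begin{theorem}[Differential rigidity on $\R^n$]\label{thm:rigid}
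Let $n\geqslant1$, and let $G$ be any group with $\Gamma\subset G\subset\Homeo(\R^n)$. Let $N$ be an acyclic manifold of dimension at most $n$, and let $\rho\colon G\to\Diff^1(N)$ be a faithful action. Then there is a homeomorphism $c\colon\R^n\to N$ such that
\[
\rho(g)=c\circ g\circ c^{-1}\qquad\text{for all } g\in G.
\]
If $\rho(\Gamma_0)\subset\Diff^\beta(N)$ for some $\beta\in(1,\infty]$, then $c$ is a $C^\beta$ diffeomorphism. In particular, $\Gamma$ is $C^\alpha$-rigid for every $\alpha>1$.
\end{theorem}

Some differentiability has to be assumed: for $n=1$, blowing up an orbit of $\Gamma$ gives a faithful action by homeomorphisms that is not minimal. The map $c$ is built from $\Gamma_0$ alone (Propositions~\ref{prop:top} and~\ref{prop:reg}). So this finitely presented group already singles out the standard $\R^n$ among acyclic $n$-manifolds. For $n=4$, it acts analytically on $\R^4$ and has no faithful $C^\beta$ action, $\beta>1$, on any exotic $\R^4$.

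The proof starts with Smith theory, which provides an origin and $n$ coordinate axes in $N$. This is a familiar way to obstruct actions on acyclic manifolds; see Bridson and Vogtmann \cite{BV}. On each axis, a theorem of Bonatti, Monteverde, Navas and Rivas \cite{BMNR} gives hyperbolic fixed points, as it does in \cite{MW}. These assemble into a local conjugacy. Their multipliers then prevent lifts of paths from escaping to infinity, which makes the conjugacy global.

\subsection*{Application: critical regularity}

\begin{corollary}[Critical regularity on $\R^n$]\label{cor:crit}
Let $f\in\Homeo(\R^n)$ and $\beta\in(1,\infty]$. The group $\langle\Gamma,f\rangle$ embeds in $\Diff^\beta(\R^n)$ if and only if $f\in\Diff^\beta(\R^n)$. Consequently, there is a continuum of isomorphism classes of finitely generated groups of each of the following kinds:
\begin{enumerate}
\item for each $\alpha\in[1,\infty)$, subgroups of $\Diff^\alpha(\R^n)$ of critical regularity $\alpha$;
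\item for each $\alpha\in(1,\infty]$, subgroups of $\bigcap_{1\leqslant\beta<\alpha}\Diff^\beta(\R^n)$ that do not embed in $\Diff^\alpha(\R^n)$.
\end{enumerate}
\end{corollary}

\subsection*{Other open manifolds}
One might hope to prove Corollary~\ref{cor:crit} by finding an example supported in a ball and extending it by the identity. This is impossible when $n\geqslant2$, because the Thurston stability theorem has a converse on open manifolds. Recall that a group is \emph{locally indicable} if each of its nontrivial finitely generated subgroups maps onto $\Z$.

\begin{theorem}[Smoothing]\label{thm:flex}
Let $M$ be an open manifold of dimension at least $2$. For a countable group $G$, the following are equivalent:
\begin{enumerate}
\item $G$ is locally indicable;
\item $G$ has a faithful $C^1$ action on $M$ that is trivial on a nonempty open set;
\item $G$ has a faithful $C^\infty$ action on $M$ that is trivial on a nonempty open set.
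\end{enumerate}
\end{theorem}

Thus the interval groups of Kim and Koberda all act faithfully and smoothly on the plane, and so does every countable group of compactly supported $C^1$ diffeomorphisms of any $\R^n$. In dimension one, the implication $(1)\Rightarrow(2)$ fails by a theorem of Navas \cite{Navas}.

Groups supported in a ball therefore detect no regularity above $C^1$ on these manifolds. They do detect the step from Lipschitz to $C^1$.

\begin{theorem}\label{thm:lip}
There is a finitely generated group that acts faithfully on every manifold of positive dimension by bi-Lipschitz homeomorphisms supported in a ball, and has no faithful $C^1$ action on any manifold whose mod $2$ Betti numbers are finite.
\end{theorem}

The example of deck transformations shows that the last hypothesis cannot be dropped.

\subsection*{Remaining questions}
We do not know whether Corollary~\ref{cor:crit} has an analogue on the interior of every compact manifold with boundary. Our proof uses the finite symmetries of $\R^n$, and Theorem~\ref{thm:flex} shows that some global ingredient is needed. We also do not know whether the groups $\langle\Gamma,f\rangle$ gain regularity when allowed to act on $\R^m$ with $m>n$.

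\section{Proof of Theorem~\ref{thm:reco}: map recognition}\label{sec:reco}

We first fix notation for $H$. Write $s=\tan\pi x$, and let $\Lambda=\{4^i9^j\mid i,j\in\Z\}$, a dense subgroup of $\R_{>0}$. For $t\in\Z[1/6]$ and $\lambda\in\Lambda$, let $u_t$ and $d_\lambda$ be the lifts of $s\mapsto s+t$ and $s\mapsto\lambda s$ that fix $\frac12$. The map $w(x)=x+\frac12$ lifts $s\mapsto-1/s$. Put
\[
d=d_4,\qquad v_t=wu_tw^{-1},\qquad z=w^2 .
\]
The translation $z$ is central in $H$, and
\begin{equation}\label{eq:rel}
du_td^{-1}=u_t^4,\qquad wd_\lambda w^{-1}=d_\lambda^{-1},\qquad w=u_1v_1u_1 .
\end{equation}
For the last relation, note that both sides lift $s\mapsto-1/s$ and send $0$ to $\frac12$. For $t\neq0$ we have $\Fix(u_t)=\frac12+\Z$ and $\Fix(v_t)=\Z$, while $\Fix(d)=\frac12\Z$. The reflection $x\mapsto-x$ commutes with $d$ and conjugates $u_t$ and $v_t$ to their inverses.

The preimage $X\subset\R$ of $\Q\cup\{\infty\}$ is a single $H$-orbit, containing $0$ and $\frac12$. The stabilizer of $\frac12$ is the solvable group $B=\{u_td_\lambda\}$. Every $H$-orbit is dense, since the maps $u_t$ act minimally on $I$ and the intervals $w^k(I)$ cover $\R$.

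\begin{lemma}\label{lem:H}
The group $H$ is finitely presented, perfect, and normally generated by $w$.
\end{lemma}

\begin{proof}
It is an extension of the finitely presented group $\PSL(2,\Z[1/6])$ \cite{BS} by $\langle z\rangle$. As $\Z[1/6]$ is a Euclidean ring, the $u_t$ and $v_t$ generate $H/\langle z\rangle$, and by \eqref{eq:rel} they generate $H$. Now $u_t=[d,u_{t/3}]$, so $H$ is perfect. Killing $w$ identifies $v_t$ with $u_t$, so the resulting quotient is abelian, hence trivial.
\end{proof}

Let $G$ be as in Theorem~\ref{thm:reco}, and let $G_c$ be its normal subgroup of compactly supported elements. By a \emph{box} we mean a product of compact intervals.

\begin{lemma}\label{lem:small}
Every nonempty open set $U\subset\R^n$ contains the supports of two noncommuting elements of $G_c$.
\end{lemma}

\begin{proof}
The iterates of $(d^{-1},\dots,d^{-1})$ contract each compact subset of $I^n$ to $0$, and the $H^n$-orbit of $0$ is dense. So every nonempty open set contains the support of a nontrivial element of $G_c$. Take one such element $g$ in $U$, and a second one in an open set $V\subset U$ with $g(V)\cap V=\emptyset$.
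\end{proof}

A homeomorphism that commutes with $H^n$ preserves $\Fix(v_1,\dots,v_1)=\Z^n$, and is determined by the image of $0$. Hence the centralizer of $H^n$ is the group $\Z^n$ of integer translations.

Now let $\phi\colon G\to\Homeo(\R^n)$ be injective and equal to the identity on $H^n$, and let $\sigma\in W$ be the map $x\mapsto-x$. Then $\phi(\sigma)\sigma$ centralizes $H^n$, so
\[
\phi(\sigma)(x)=2m-x\qquad\text{for some } m\in(\tfrac12\Z)^n .
\]
After conjugating $\phi$ by an integer translation, we may assume that $m\in\{0,\frac12\}^n$. We will show that $\phi$ is then the inclusion.

\begin{lemma}\label{lem:refl}
Let $g\in G$ be supported in a box $Q$. Let $h\in H^n$ satisfy $h(0)\notin Q$, and put $y=h(m)$. Then $\phi(g)(y)\in y+\Z^n$.
\end{lemma}

\begin{proof}
The involution $\iota=h\sigma h^{-1}$ fixes $h(0)$ and acts on each coordinate by a decreasing map. So $\iota(Q)\cap Q=\emptyset$. Therefore $g$ commutes with $\iota g\iota$, which means that $\iota$ commutes with $g\iota g\iota$. Put $f=\phi(g)$. The only fixed point of $\phi(\iota)=h\phi(\sigma)h^{-1}$ is $y$, so $y$ is fixed by $f\phi(\iota)f\phi(\iota)$. That is,
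\begin{equation}\label{eq:refl}
f(y)=\phi(\iota)\bigl(f^{-1}(y)\bigr).
\end{equation}

Define $b\in H^n$ by $b_i=v_t$ if $m_i=0$ and $b_i=u_t$ if $m_i=\frac12$, where $t\neq0$ is so small that $hb(0)\notin Q$. Since $hb(m)=y$, equation \eqref{eq:refl} also holds with $hb$ in place of $h$. As $\phi(\sigma)$ conjugates $b$ to $b^{-1}$, this substitution replaces $\phi(\iota)$ by $hb^2h^{-1}\phi(\iota)$. Comparing the two equations, we find that $hb^2h^{-1}$ fixes $f(y)$. Its fixed set is $h(m+\Z^n)=y+\Z^n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reco}]
Suppose first that $m_i=\frac12$ for some $i$, and let $g$ be supported in a box $Q\subset I^n$. Given $y\in X^n$, choose $h$ with $h(m)=y$. Replacing $h_i$ by $h_iu_t$ does not change $h(m)$, and the points $h_iu_t(0)$ are dense in the interval $h_i(I)$, which has length $1$. So we can arrange that $h(0)\notin Q$. By Lemma~\ref{lem:refl} and continuity, $\phi(g)$ is an integer translation. Since $\phi$ is injective, all elements with compact support in $I^n$ commute, contrary to Lemma~\ref{lem:small}.

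Thus $m=0$. Lemma~\ref{lem:refl} now says that if $g$ is supported in a box $Q$, then $\phi(g)$ agrees with an integer translation on each component of $\R^n\smallsetminus Q$. Each end of $\R^n$ therefore defines a morphism $G_c\to\Z^n$, which vanishes on $[G_c,G_c]$. All components of $\R^n\smallsetminus Q$ are unbounded, so we conclude:
\begin{equation}\label{eq:supp}
\text{if $g\in[G_c,G_c]$ is supported in a box $Q$, then so is $\phi(g)$.}
\end{equation}

Suppose that $\phi(f)(x)\neq f(x)$ for some $f\in G$ and $x\in\R^n$. Choose a box neighborhood $Q$ of $x$ and a box $Q'\supset f(Q)$ disjoint from $\phi(f)(Q)$. By Lemma~\ref{lem:small} there is a nontrivial $g\in[G_c,G_c]$ supported in $Q$. By \eqref{eq:supp}, applied to $g$ and to $fgf^{-1}$, the map $\phi(fgf^{-1})$ is supported in $\phi(f)(Q)\cap Q'=\emptyset$. This contradicts injectivity, so $\phi$ is the inclusion.

The last assertion of the theorem follows, because no nontrivial translation commutes with $\sigma$.
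\end{proof}

\section{Topological rigidity}\label{sec:top}

In this section we prove the following.

\begin{proposition}\label{prop:top}
Let $N$ be an acyclic manifold of dimension at most $n$, and let $\rho\colon\Gamma_0\to\Diff^1(N)$ be faithful. There is a homeomorphism $c\colon\R^n\to N$ with $\rho(h)=chc^{-1}$ for all $h\in H^n$.
\end{proposition}

We rely on three known results.

\begin{theorem}[Thurston \cite{Thurston}]\label{thm:Thurston}
The group of $C^1$ diffeomorphisms of a connected manifold that fix a given point, with derivative the identity there, is locally indicable. In particular, it has no nontrivial finitely generated perfect subgroup.
\end{theorem}

\begin{theorem}[{\cite[Theorems 1.3 and 1.7, Proposition 1.6]{BMNR}}]\label{thm:BMNR}
Let $\langle a,b\mid aba^{-1}=b^k\rangle$, $k\geqslant2$, act on a compact interval by orientation preserving $C^1$ diffeomorphisms, with nonabelian image and no global fixed point in the interior. Then the action on the interior is minimal and is topologically conjugate to an affine action, and $a$ has derivative $k$ at its interior fixed point.
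\end{theorem}

\begin{theorem}[Smith, Bochner; see \cite{Bredon,BV}]\label{thm:Smith}
The fixed set of a finite $2$-group of $C^1$ diffeomorphisms of an acyclic manifold is a nonempty acyclic $C^1$ submanifold. Near each fixed point, the action is linear in some $C^1$ chart.
\end{theorem}

\subsection{Actions on a line}
Rigidity of circle actions of groups such as $\PSL(2,\Z[1/6])$ is well studied; see \cite{WZ,BFS}. We give a direct proof of the statement that we need. Its first step is an argument of Calegari \cite{Calegari}, also used in \cite{MW}.

\begin{lemma}\label{lem:line}
Let $L$ be a $C^1$ manifold homeomorphic to $\R$, and let $\rho\colon H\to\Diff^1(L)$ be nontrivial. There is a homeomorphism $c\colon\R\to L$ with $\rho(h)=chc^{-1}$ for all $h\in H$, and $\rho(d)$ has derivative $4$ at $c(0)$.
\end{lemma}

\begin{proof}
Since $H$ is perfect, it preserves orientation. A fixed point of $\rho(z)$ would be fixed by every increasing square root of $\rho(z)$, hence by the conjugates of $w$, hence by $H$. The derivative of $H$ there would be trivial, contrary to Theorem~\ref{thm:Thurston}. So $\rho(z)$ has no fixed point, and we orient $L$ so that $\rho(w)(y)>y$ for all $y$.

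The solvable group $B$ preserves a probability measure on the circle $L/\rho(z)$. By \eqref{eq:rel}, each $\rho(u_t)$ and $\rho(d_\lambda)$ has translation number zero with respect to $\rho(z)$. It therefore has a fixed point in $L$, and so it fixes every point lying over the support of the measure. Thus $B$ has a global fixed point $y_0\in L$, and we can define an equivariant map
\[
c_0\colon X\to L,\qquad c_0\bigl(h(\tfrac12)\bigr)=\rho(h)(y_0).
\]
We have $c_0(\frac12)<c_0(1)$, and hence $c_0(h(\frac12))<c_0(h(1))$ for all $h\in H$. Given $x<x'$ in $X$, take a finite ideal polygon of the Farey tessellation whose vertices include their projections. Since $\PSL(2,\Z)$ is transitive on oriented Farey edges, any two consecutive lifts of its vertices form a pair $(h(\frac12),h(1))$. So $c_0(x)<c_0(x')$.

The map $q(y)=\sup\{x\in X\mid c_0(x)\leqslant y\}$ from $L$ to $\R$ is nondecreasing, proper and equivariant. Its image contains $X$, so it is continuous and onto. The group $\langle d,u_1\rangle$ preserves the bounded open interval $J=q^{-1}(I)$, and acts on it with nonabelian image and no global fixed point. By Theorem~\ref{thm:BMNR} it acts minimally on $J$. The union of the interiors of the fibers of $q$ in $J$ is a proper invariant open subset, so it is empty. Applying powers of $w$, we see that all fibers of $q$ are points. Take $c=q^{-1}$. The value of the derivative is given by Theorem~\ref{thm:BMNR}.
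\end{proof}

\subsection{The coordinate axes}
From now on $\rho$ is as in Proposition~\ref{prop:top}. Let $E\cong(\Z/2)^n$ be the group of diagonal matrices in $W$, and let $E_i\subset E$ be the subgroup fixing the $i$th coordinate. The $i$th factor $H_i$ of $H^n$ commutes with $E_i$.

\begin{lemma}\label{lem:axes}
We have $\dim N=n$, and $\rho(E)$ has a unique fixed point $o$. Each $L_i=\Fix(\rho(E_i))$ is a line on which $H_i$ acts nontrivially. In some $C^1$ chart centered at $o$, the $L_i$ are the coordinate axes.
\end{lemma}

\begin{proof}
Let $o$ be a fixed point given by Theorem~\ref{thm:Smith}. By local linearization, the set of points where an involution has the $1$-jet of the identity is open and closed. So $E$ acts faithfully on $T_oN$, and the characters of this representation span the dual group $E^*\cong(\Z/2)^n$. Hence $\dim N=n$, and these characters form a basis $\chi_1,\dots,\chi_n$. None is trivial, so $o$ is isolated in the connected set $\Fix(\rho(E))$, and is its only point.

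It follows that $W$ fixes $o$, so the set $\{\chi_1,\dots,\chi_n\}$ is invariant under permutations of coordinates. If $n\geqslant2$, it contains a vector other than $0$ and $(1,\dots,1)$. The orbit of such a vector has at least $n$ elements, so it is the whole basis. Thus all $\chi_j$ have the same number of nonzero coordinates, and no two of them differ in just one coordinate. In other words, their restrictions to $E_i$ are pairwise distinct.

If $H_i$ fixed $o$, its derivative would commute with $E_i$ and hence be diagonal. As $H_i$ is perfect, this derivative would be trivial, and Theorem~\ref{thm:Thurston} would contradict faithfulness. So $H_i$ moves $o$, and the $H_i$-invariant acyclic manifold $L_i$ has positive dimension. At most one $\chi_j$ is trivial on $E_i$, so $L_i$ is a line. The character of $E$ on $T_oL_i$ is the $i$th coordinate, and a chart linearizing $E$ has the required property.
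\end{proof}

Lemma~\ref{lem:line} gives $H_i$-equivariant homeomorphisms $c_i\colon\R\to L_i$. The copy of $d$ in $H_i$ commutes with $E$, so it fixes $o$. Therefore $o=c_i(w^{k_i}(0))$ for some $k_i\in\Z$.

We will no longer use $W$. Precomposing $\rho|_{H^n}$ with an inner automorphism only conjugates it by an element of $\rho(H^n)$. We do so with the conjugation by $(w^{k_1},\dots,w^{k_n})$, and replace $c_i$ by $c_i\circ w^{k_i}$. We may thus assume that
\[
c_i(0)=o\qquad\text{for all } i .
\]
Now an element of $H_j$ that fixes $0$ also fixes $o$. For $i\neq j$ it commutes with $H_i$, so it fixes the $H_i$-orbit of $o$, and hence all of $L_i$. In particular there is a well defined equivariant map
\[
c\colon X^n\to N,\qquad c(h(0))=\rho(h)(o).
\]

Let $\delta_i$ be the copy of $d^{-1}$ in $H_i$. By Theorem~\ref{thm:BMNR}, applied on the closure of $c_i(I)$, the derivative $D_o\rho(\delta_i)$ is $\frac14$ on $T_oL_i$. It is $1$ on the other axes. Put
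\[
a=\delta_1\cdots\delta_n,\qquad a_i=a\delta_i^{-1}.
\]
Then $D_o\rho(a)=\frac14\id$, so the basin $\Omega=\{y\in N\mid\rho(a)^k(y)\to o\}$ is open. It is invariant under each $\rho(\delta_i)$ and contains each $c_i(I)$. The basin of $0$ for $a$ itself is $I^n$.

\subsection{The local conjugacy}

\begin{lemma}\label{lem:local}
The restriction of $c$ to $X^n\cap I^n$ extends to a homeomorphism $I^n\to\Omega$.
\end{lemma}

\begin{proof}
Work in the chart of Lemma~\ref{lem:axes}, with the sup norm. Choose $\varepsilon>0$ so that $\|D\rho(a_i)-D_o\rho(a_i)\|\leqslant\frac18$ on $C=[-2\varepsilon,2\varepsilon]^n$ for all $i$, and put $C'=(-\varepsilon,\varepsilon)^n$. Write $y\in C$ as $\bar y+y^\perp$, where $\bar y$ is its projection to the $i$th axis. Since $\rho(a_i)$ fixes $\bar y$,
\[
\bigl|\rho(a_i)(y)-\bar y-\tfrac14y^\perp\bigr|\leqslant\tfrac18|y^\perp| .
\]
So $\rho(a_i)$ multiplies $|y^\perp|$ by at most $\frac38$, and changes the $i$th coordinate by at most $\frac18|y^\perp|$. Its iterates therefore keep $C'$ inside $C$, and converge on $C'$ to a continuous map $p_i\colon C'\to L_i$, with uniform error $O((3/8)^k)$.

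The maps $p_i$ separate the points of $C'$. Indeed, let $y\neq y'$, and choose $i$ so that the $i$th coordinate of $\xi=y-y'$ has maximal absolute value. The vector $\xi'=\rho(a_i)(y)-\rho(a_i)(y')$ satisfies $|\xi'_i|\geqslant\frac78|\xi|$, and $|\xi'_j|\leqslant\frac38|\xi|$ for $j\neq i$. By induction, the $k$th iterates of $y$ and $y'$ are at distance at least $(7/8)^k|\xi|$. Given the rate of convergence, this forces $p_i(y)\neq p_i(y')$.

Since $a$ commutes with $a_i$, the limit $p_i=\lim\rho(a_i)^k$ exists and is continuous on all of $\Omega$, and
\[
\Pi=(c_1^{-1}p_1,\dots,c_n^{-1}p_n)\colon\Omega\to\R^n
\]
is injective, with $\Pi(o)=0$ and $\Pi\circ\rho(a)=a\circ\Pi$. By invariance of domain, $\Pi$ is an open embedding. Its image is an $a$-invariant neighborhood of $0$ contained in the basin $I^n$, so it equals $I^n$.

It remains to see that $c(x)\in\Omega$ and $\Pi(c(x))=x$ for $x\in X^n\cap I^n$. We argue by induction on the number of nonzero coordinates of $x$, the case $x=0$ being clear. Given $i$, let $x'$ be obtained from $x$ by setting the $i$th coordinate to $0$, and write $x=h(x')$ with $h\in H_i$. Then $a_i^k(x)=ha^k(x')$. So, provided that $c(x')\in\Omega$,
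\begin{equation}\label{eq:limit}
\rho(a_i)^k\bigl(c(x)\bigr)=\rho(h)\rho(a)^k\bigl(c(x')\bigr)\longrightarrow\rho(h)(o)=c_i(x_i).
\end{equation}
By induction this applies when $x_i\neq0$. As $\Omega$ is open, is $\rho(a_i)$-invariant and contains $c_i(x_i)$, we get $c(x)\in\Omega$. Then \eqref{eq:limit} holds for every $i$, and says that $\Pi(c(x))=x$.
\end{proof}

\subsection{From local to global}

\begin{proof}[Proof of Proposition~\ref{prop:top}]
The $H^n$-translates of $I^n$ cover $\R^n$, and $X^n$ is dense. By Lemma~\ref{lem:local} and equivariance, $c$ extends to an equivariant local homeomorphism $c\colon\R^n\to N$.

We claim that $c$ lifts paths. Let $F_i^\pm\subset N$ be the set of fixed points of $\rho(\delta_i)$ at which its derivative has determinant $4^{\pm1}$. The sets $F_i^+$ and $F_i^-$ are closed and disjoint. If $x\in X^n$ and $x_i=k/2$ with $k\in\Z$, then $x=h(0)$ for some $h$ with $h_i=w^k$. By \eqref{eq:rel}, $h^{-1}\delta_ih$ equals $\delta_i$ for even $k$ and $\delta_i^{-1}$ for odd $k$. Using density, we obtain
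\[
c(\{x_i\in\Z\})\subset F_i^-,\qquad c(\{x_i\in\tfrac12+\Z\})\subset F_i^+ .
\]
Let $\gamma\colon[0,1]\to N$ be a path, and let $\tilde\gamma$ be a lift of $\gamma$ defined on $[0,t_0)$. If the $i$th coordinate of $\tilde\gamma$ were unbounded, it would take values both in $\Z$ and in $\frac12+\Z$ at times arbitrarily close to $t_0$. Then $\gamma(t_0)\in F_i^+\cap F_i^-$, which is impossible. So $\tilde\gamma(t)$ has an accumulation point as $t\to t_0$, and a local inverse of $c$ at that point extends the lift. This proves the claim.

A local homeomorphism between connected manifolds that lifts paths is a covering map. The fiber $c^{-1}(o)$ is discrete and invariant under the maps $v_t$ in each factor, so it is contained in $\Z^n$. If $k\in c^{-1}(o)$, then the translation by $k$ is a central element of $H^n$ whose image under $\rho$ fixes $o$. This image then fixes the dense set $c(X^n)$, so $k=0$ by faithfulness. Thus the covering has one sheet.
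\end{proof}

\section{Regularity of conjugacies}\label{sec:reg}

We keep the notation of Section~\ref{sec:top}. The next proposition is a higher dimensional counterpart of \cite[Proposition 4.1]{MW}, and follows the same plan: linearize one contraction, then use a dense group of dilations commuting with it.

\begin{proposition}\label{prop:reg}
If $\rho(H^n)\subset\Diff^\beta(N)$ for some $\beta\in(1,\infty]$, then $c$ is a $C^\beta$ diffeomorphism.
\end{proposition}

It matters here that $D_o\rho(a)$ is scalar, because linearization then causes no loss of regularity. This case of Sternberg's theorem is classical, and we recall the argument.

\begin{lemma}\label{lem:lin}
Let $g$ be a germ of $C^\beta$ diffeomorphism of $(\R^n,0)$, $\beta\in(1,\infty]$, with $D_0g=\frac14\id$. There is a $C^\beta$ germ $\ell$, tangent to the identity, with $\ell\circ g=\frac14\ell$.
\end{lemma}

\begin{proof}
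Assume first that $\beta<\infty$, and let $k=\lfloor\beta\rfloor$. Since $4^{-j}\neq4^{-1}$ for $j\geqslant2$, a polynomial change of coordinates reduces the $k$-jet of $g$ to $\frac14\id$. Consider the Banach space of $C^\beta$ maps $\psi$, from the closed ball of radius $\varepsilon$ to $\R^n$, with zero $k$-jet at $0$. We norm it by the H\"older seminorm of $D^k\psi$, or by the sup norm of $D^k\psi$ if $\beta=k$.

Let $\mathcal T\psi=4\,\psi\circ g$. In the chain rule for $D^k(\psi\circ g)$, the term $(D^k\psi\circ g)(Dg)^{\otimes k}$ contributes at most $(4^{-\beta}+o(1))\|\psi\|$ to the norm as $\varepsilon\to0$. The other terms involve lower derivatives of $\psi$, and contribute $o(1)\|\psi\|$. So $\|\mathcal T\|\leqslant4^{1-\beta}+o(1)<1$ for small $\varepsilon$. Solve $\psi=\mathcal T\psi+(4g-\id)$, and take $\ell=\id+\psi$.

A $C^1$ germ at $0$ that commutes with $\frac14\id$ is linear, so $\ell$ is unique. This gives the case $\beta=\infty$, since the equation $\ell=4^j\ell\circ g^j$ spreads each finite regularity to a fixed neighborhood of $0$.
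\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:reg}]
Apply Lemma~\ref{lem:lin} to $\rho(a)$ at $o$, and extend by iteration. We get a $C^\beta$ diffeomorphism $\ell\colon\Omega\to\R^n$ conjugating $\rho(a)$ to $\frac14\id$, and we may assume that $D_o\ell$ sends $T_oL_i$ to the $i$th axis.

Let $h=(d_{\lambda_1},\dots,d_{\lambda_n})$. The map $\ell\rho(h)\ell^{-1}$ commutes with $\frac14\id$, so it is linear. It preserves each axis, and $d_{\lambda_j}$ acts trivially on $L_i$ for $i\neq j$. So it equals $\mathrm{diag}(\mu_1(\lambda_1),\dots,\mu_n(\lambda_n))$ for some morphisms $\mu_i\colon\Lambda\to\R_{>0}$. For $\lambda>1$ the point $0$ is topologically repelling for $d_\lambda$, so $\mu_i(\lambda)\geqslant1$. Thus $\mu_i$ is monotone. As $\mu_i(4)=4$, we get $\mu_i(\lambda)=\lambda$ for all $\lambda$.

Let $T\colon I^n\to\R^n$ be given by $T(x)=(\tan\pi x_1,\dots,\tan\pi x_n)$. We have shown that the homeomorphism $\theta=\ell\circ c\circ T^{-1}$ of $\R^n$ commutes with the diagonal matrices with entries in $\Lambda$. By continuity it commutes with all positive diagonal matrices. Hence
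\[
\theta(s)=\mathrm{diag}(s_1,\dots,s_n)\,\theta(1,\dots,1)
\]
on the open positive orthant. This linear map is injective, so $c$ is a local $C^\beta$ diffeomorphism on $(0,\frac12)^n$. The $H^n$-translates of this open set cover $\R^n$, and equivariance completes the proof.
\end{proof}

\section{Differential rigidity and critical regularity}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
Let $c$ be given by Proposition~\ref{prop:top}, applied to $\rho|_{\Gamma_0}$. The morphism $g\mapsto c^{-1}\rho(g)c$ is injective on $G$ and is the identity on $H^n$. By Theorem~\ref{thm:reco}, it is the conjugation by an integer translation. Composing $c$ with this translation gives the required conjugacy, and Proposition~\ref{prop:reg} gives its regularity.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:crit}]
If $\rho\colon\langle\Gamma,f\rangle\to\Diff^\beta(\R^n)$ is faithful, then Theorem~\ref{thm:rigid} gives $f=c^{-1}\rho(f)c\in\Diff^\beta(\R^n)$. The converse is clear.

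For (1), take a compactly supported function $\psi$ on $\R$ that is $C^\alpha$ but not $C^\beta$ for any $\beta>\alpha$. For (2), take one that is $C^\beta$ for all $\beta<\alpha$ but not $C^\alpha$. For small $\varepsilon>0$ the map
\[
f_\varepsilon(x)=(x_1+\varepsilon\psi(x_1),x_2,\dots,x_n)
\]
is a diffeomorphism, and $\langle\Gamma,f_\varepsilon\rangle$ has the stated property. Mark this group by a fixed finite generating tuple of $\Gamma$ followed by $f_\varepsilon$. By Theorem~\ref{thm:reco}, distinct values of $\varepsilon$ give distinct marked groups. A countable group has only countably many finite markings, so we obtain a continuum of isomorphism classes.
\end{proof}

\section{Regularity of actions on other open manifolds}

Apart from Theorem~\ref{thm:Thurston}, this section is independent of the preceding ones. We refer to \cite{DNR} for standard facts about left-orderable groups.

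\subsection{Proof of Theorem~\ref{thm:flex}}
The implication $(3)\Rightarrow(2)$ is trivial, and $(2)\Rightarrow(1)$ is Theorem~\ref{thm:Thurston}. For $(1)\Rightarrow(3)$ we glue together copies of the plane indexed by $G$. The construction is modeled on the description, due to Haefliger and Reeb \cite{HR}, of a foliated plane as a line bundle over a non-Hausdorff $1$-manifold.

By theorems of Brodskii and Conrad (see \cite{DNR}), a locally indicable group $G$ has a Conradian order, and the convex jumps of this order form a family of pairs of subgroups $(C_j^-,C_j^+)$ with the following properties.
\begin{itemize}
\item Each $g\neq1$ lies in $C_j^+\smallsetminus C_j^-$ for exactly one index $j=j(g)$.
\item For $i\neq j$, either $C_j^+\subset C_i^-$ or $C_i^+\subset C_j^-$.
\item $C_j^-$ is the kernel of a nontrivial morphism $\chi_j\colon C_j^+\to\R$.
\end{itemize}
There are countably many indices. So we can choose pairwise disjoint nondegenerate intervals $[a_j,b_j]\subset(0,1)$, with $b_i<a_j$ whenever $C_j^+\subset C_i^-$. Put $b(g)=b_{j(g)}$ and $b(1)=+\infty$. For each $s\in\R$, the set
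\[
G_s=\{g\in G\mid b(g)>s\}
\]
is a subgroup. It equals $G$ for $s\leqslant0$, equals $C_j^+$ for $s\in[a_j,b_j)$, and is trivial for $s\geqslant1$.

Choose smooth functions $\varphi_j$ on $[a_j,b_j)$ that vanish near $a_j$ and tend to $+\infty$ at $b_j$. Define morphisms $\tau_s\colon G_s\to\R$ by $\tau_s=\varphi_j(s)\chi_j$ if $s\in[a_j,b_j)$, and $\tau_s=0$ if $s$ lies in no such interval. For fixed $g\neq1$, we have $\tau_s(g)=0$ for all $s\leqslant a_{j(g)}$, since $g\in C_i^-$ whenever $b_i<a_{j(g)}$. Hence
\begin{equation}\label{eq:tau}
s\mapsto\tau_s(g)\text{ is smooth on }(-\infty,b(g)),\text{ and }|\tau_s(g)|\to\infty\text{ as }s\to b(g).
\end{equation}

Let $S$ be the quotient of $G\times\R^2$ by the relation
\[
(gk,s,x)\sim(g,s,x+\tau_s(k))\qquad\text{for } k\in G_s .
\]
This is an equivalence relation, because each $\tau_s$ is a morphism. Each sheet $\{g\}\times\R^2$ injects into $S$. Two distinct sheets, indexed by $g$ and $gk$, are glued along the open half-planes $\{s<b(k)\}$. By \eqref{eq:tau}, the gluing map is a smooth diffeomorphism whose graph is closed in $\R^2\times\R^2$. So $S$ is a Hausdorff, second countable, smooth surface.

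The sheets form an open cover of $S$ in which every finite intersection is a plane or an open half-plane. By the nerve theorem $S$ is contractible, so it is diffeomorphic to $\R^2$. Left multiplication defines a smooth action of $G$ on $S$. This action is trivial on $\{s\leqslant0\}$. It is faithful, since it freely permutes the disjoint half-planes $\{g\}\times\{s>1\}$.

The region $\{s\geqslant-1\}$ is bounded by a properly embedded smooth line. By the Schoenflies theorem it is diffeomorphic to a closed half-plane. Taking its product with $\R^{\dim M-2}$, we get a faithful smooth action of $G$ on a closed half-space, trivial on a neighborhood of the boundary. Finally, the open manifold $M$ contains a properly embedded closed half-space, namely a regular neighborhood of a proper smooth ray. Extend the action by the identity. \qed

\subsection{Proof of Theorem~\ref{thm:lip}}
All cohomology below has coefficients in $\Z/2$. We will force a global fixed point by the classical covering argument behind the Borsuk--Ulam theorem, with a torsion-free group in the role of $\Z/2$. The idea of imitating a space by a discrete group, with acyclic groups serving as cones, comes from Kan and Thurston \cite{KT}.

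\begin{lemma}\label{lem:K}
There are a countable left-orderable group $K$ and a morphism $\epsilon\colon K\to\Z/2$ such that the class $\epsilon\in H^1(K)$ is not nilpotent.
\end{lemma}

\begin{proof}
We use a real Bott tower. Let $\xi_0$ be the trivial line bundle over a point $Z_0$. Let $Z_{k+1}\to Z_k$ be the projectivization of $\xi_k\oplus\R$, and let $\xi_{k+1}$ be its tautological line bundle. Put $x_k=w_1(\xi_k)$. By the projective bundle formula, $H^*(Z_{k+1})$ is free over $H^*(Z_k)$ with basis $1,x_{k+1}$, and $x_{k+1}^2=x_kx_{k+1}$. Inductively, $x_{k+1}^{k+1}=x_k^kx_{k+1}\neq0$. As an iterated circle bundle, $Z_k$ is aspherical, and its fundamental group is poly-$\Z$, hence left-orderable. Take $K=\bigoplus_k\pi_1(Z_k)$, with $\epsilon$ equal to $x_k$ on the $k$th summand.
\end{proof}

Let $P$ be a finitely generated, infinite, simple, left-orderable group, as constructed by Hyde and Lodha \cite{HL}. Form the left-orderable group $(P\times P)\rtimes K$, where $k\in K$ swaps the two factors if $\epsilon(k)=1$ and acts trivially otherwise. Being countable, it embeds in the group $\Homeo_c(\R)$ of compactly supported homeomorphisms of the line.

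By Mather's theorem \cite{Mather}, the discrete group $\Homeo_c(\R)$ has the homology of a point. Also, its elements have roots of all orders. So each countable subgroup lies in a larger countable subgroup in which its cycles of positive degree bound and its elements have roots of all orders. Iterating, we get a countable group
\[
(P\times P)\rtimes K\subset A\subset\Homeo_c(\R)
\]
that has the cohomology of a point and is divisible. In particular, $A$ has no nontrivial finite quotient.

By \cite{NN}, $A$ embeds in a two-generator subgroup $G$ of the unrestricted wreath product $(A\,\mathrm{Wr}\,\Z)\,\mathrm{Wr}\,\Z$. This wreath product is left-orderable, so $G$ embeds in $\Homeo_+([1,2])$. By \cite[Th\'eor\`eme D]{DKN}, every countable subgroup of the latter is conjugate to a group of bi-Lipschitz maps. Letting $G$ act radially on a shell inside a coordinate ball gives the required actions. The theorem now follows from the next lemma.

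\begin{lemma}
Let $N$ be a manifold with finite mod $2$ Betti numbers. In every $C^1$ action of $A$ on $N$, the subgroup $1\times P$ acts trivially.
\end{lemma}

\begin{proof}
Let $Y$ be the manifold of unordered pairs of distinct points of $N$. By the K\"unneth and Thom isomorphisms, the complement of the diagonal in $N\times N$ has finite dimensional cohomology. By the spectral sequence of a double cover, so does $Y$. Thus $A$ acts trivially on the finite groups $H^*(N)$ and $H^*(Y)$. Since $A$ has the cohomology of a point, the restriction maps from Borel equivariant cohomology,
\[
H_A^*(N)\to H^*(N)\qquad\text{and}\qquad H_A^*(Y)\to H^*(Y),
\]
are isomorphisms.

The first isomorphism shows that $H_K^*(N)\to H^*(N)$ is onto. By the Leray--Hirsch theorem $H^*(K)$ injects into $H_K^*(N)$, so $\epsilon$ is not nilpotent in $H^*_K(N)$. The second shows that the class $\eta\in H_A^1(Y)$ of the double cover by ordered pairs is nilpotent.

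For $p\in P$, consider the $K$-invariant open set
\[
U_p=\{y\in N\mid(p,1)y\neq(1,p)y\}.
\]
The map $y\mapsto\{(p,1)y,(1,p)y\}$ from $U_p$ to $Y$ is $K$-equivariant. It pulls back the double cover to two copies of $U_p$, which $k\in K$ exchanges exactly when $\epsilon(k)=1$. So it pulls back $\eta$ to $\epsilon$, and $\epsilon$ is nilpotent in $H_K^*(U_p)$. By the relative cup product, $\epsilon$ is then nilpotent on every finite union of sets $U_p$. No such union can therefore be all of $N$.

Choose a finite generating set $\Sigma$ of $P$ containing two noncommuting elements $p,q$ and their product $pq$, and choose $y\notin\bigcup_{g\in\Sigma}U_g$. The stabilizer of $y$ in $P\times P$ contains $(g,g^{-1})$ for all $g\in\Sigma$. So it projects onto the second factor, and it contains
\[
(p,p^{-1})\,(q,q^{-1})\,\bigl(pq,(pq)^{-1}\bigr)^{-1}=(1,p^{-1}q^{-1}pq)\neq1 .
\]
Its intersection with $1\times P$ is thus a nontrivial normal subgroup of $1\times P$. By simplicity, $1\times P$ fixes $y$. Finitely generated linear groups are residually finite, so the derivative of $1\times P$ at $y$ is trivial. Theorem~\ref{thm:Thurston} completes the proof.
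\end{proof}

\end{document}
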